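\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Isom}{Isom}
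\DeclareMathOperator{\Diam}{Diam}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\bpr}{\noindent \textbf{Proof}: ~}
\newcommand{\epr}{~$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Property~A, Nagata dimension and $L^p$-distortion of homogeneous Riemannian manifolds, with constants depending only on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a homogeneous Riemannian manifold of dimension $n$ has a linear A-profile in every $L^p$, at all scales, with a slope depending only on $n$. The logarithmic bounds on the $L^p$-distortion of its finite subsets therefore hold with a constant depending only on $n$. Both facts come from a sharper one: the Nagata dimension of such a manifold is $n$, with a constant depending only on $n$. We also bound the doubling constant of a homogeneous manifold of polynomial growth in terms of its dimension. For compact Lie groups this proves a conjecture of Eldredge, Gordina and Saloff-Coste.
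\medskip

\noindent{\sl Mathematics Subject Classification:} Primary 51F30; Secondary 22E15, 53C30.

\noindent{\sl Key words and Phrases:} Property~A, distortion, Nagata dimension, uniform doubling, Lie groups.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{T}, Tessera made Yu's Property~A quantitative and showed, using \cite{T2}, that the resulting profile is linear for every homogeneous Riemannian manifold $X$. He deduced that a finite $1$-discrete subset $Y\subset X$ embeds into $L^p$, $p\geq 2$, with distortion at most $C(\log\Diam Y)^{1/p}$. His constants depend on $X$, through a quasi-isometry with a solvable Lie group. Here we prove that they can be chosen to depend only on $\dim X$. Nothing is assumed about the curvature, the injectivity radius or the isometry group.

All manifolds are connected. We write $V(r)$ for the volume of a ball of radius $r$ in a homogeneous manifold, and $c_p(Y)$ for the least bi-Lipschitz distortion of an embedding of $Y$ into $L^p$.

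\subsection*{Uniform quantitative Property~A}

\begin{defn}[\cite{T}]
A metric measure space $X$ has Property $A(J,p)$ if for each $t>0$ there is a $1$-Lipschitz map $x\mapsto\psi_{t,x}$ from $X$ to $L^p(X)$ such that $\psi_{t,x}$ vanishes outside $B(x,t)$ and has norm at least $J(t)$. The property is \emph{equivariant} if these maps commute with the measure-preserving isometries of $X$.
\end{defn}

Only integer scales occur in \cite{T}. We allow all $t>0$.

\begin{ThmIntro}\label{thmA}\textnormal{(see Section~\ref{appA})}
For every $n$ there is $a_n>0$ such that every homogeneous Riemannian manifold $X$ of dimension $n$ has Property $A(J,p)$ with $J(t)=a_nt$, for all $1\leq p<\infty$. If $\Isom(X)$ is amenable, the equivariant property holds with the same $J$.
\end{ThmIntro}

We obtain this from a statement about coverings. An \emph{$r$-chain} is a finite sequence of points whose consecutive distances are at most $r$. A set is \emph{$(r,\Delta)$-small} if every $r$-chain in it has diameter at most $\Delta$. A metric space has \emph{Nagata dimension at most $n$ with constant $C$} if, for every $r>0$, it is a union of $n+1$ sets that are $(r,Cr)$-small.

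\begin{ThmIntro}\label{thmN}\textnormal{(see Section~\ref{appN})}
For every $n$ there is $C_n$ such that every homogeneous Riemannian manifold of dimension $n$ has Nagata dimension at most $n$ with constant $C_n$.
\end{ThmIntro}

The bound $n$ is exact, since the Nagata dimension is at least the topological dimension. Lang and Schlichenmaier \cite{LS} proved that homogeneous Hadamard manifolds have finite Nagata dimension, and Higes and Peng \cite{HP} treated all connected Lie groups. In these results the constant depends on the group and on the metric.

\subsection*{$L^p$-distortion of finite subsets}

For a finite metric space $Y$ with at least two points, let $\Phi(Y)$ be the ratio of its diameter to its least positive distance.

\begin{CorIntro}\label{corD}\textnormal{(see Section~\ref{appA})}
There is $C_n'$ such that every such subset $Y$ of a homogeneous Riemannian manifold of dimension $n$ satisfies, for all $1\leq p<\infty$,
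$$c_p(Y)\leq C_n'\,\big(\log\min\{2\Phi(Y),|Y|\}\big)^{1/\max(p,2)}.$$
\end{CorIntro}

For $n\geq5$ the exponent is optimal for every $p$ and for both parameters. This is shown by balls in discrete Heisenberg groups: see \cite{LN} for $p>1$ and \cite{NY} for $p=1$.

\subsection*{Uniform doubling}

Eldredge, Gordina and Saloff-Coste \cite{EGS} conjectured that the left-invariant Riemannian metrics on a compact connected Lie group have uniformly bounded doubling constants. They proved this for $SU(2)$, and later obtained the same property for quotients of $SU(2)\times\R^n$ \cite{EGS2} and for nilpotent groups \cite{EGS3}. Other cases are treated in \cite{BZ,So}. The first step towards Theorem~\ref{thmN} settles the conjecture.

\begin{ThmIntro}\label{thmV}\textnormal{(see Section~\ref{appN})}
For every $n$ there is $D_n$ such that every homogeneous Riemannian manifold $X$ of dimension $n$ with polynomial growth, and in particular every compact one, satisfies
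$$V(2r)\leq D_nV(r)\qquad\forall r>0.$$
If $X$ is compact, the first positive eigenvalue of its Laplacian is at most $16D_n/\Diam(X)^2$.
\end{ThmIntro}

Doubling implies polynomial growth, so the hypothesis is necessary.

\begin{rem}
The constant $D_n$ can be computed from the proof. The constants $a_n$, $C_n$ and $C_n'$ come from a compactness argument, and we have no estimate for them in terms of $n$.
\end{rem}

\subsection*{Method of proof}

We replace a ball by an arbitrary connected neighbourhood $U$ of the identity in a Lie group. If short products of elements of $U$ have bounded adjoint eigenvalues, a bounded power of $U$ is doubling. If some eigenvalue is large, the group fibres, locally and approximately, over a symmetric space. The fibres are again described by a connected neighbourhood of the identity, which permits an induction.

Several ingredients are borrowed. Lemma~\ref{norm} is a form of Bochi's inequality for the joint spectral radius \cite{Bo}. The use of Brouwer's theorem in Lemma~\ref{body} is modelled on Goto's proof of Yamabe's theorem \cite{Go}. Lemma~\ref{hur}(b) is the Hurewicz theorem of \cite{BDLM}. Successive valuations are used to decompose linear groups in \cite{GTY}, and residue fields of ultrapowers describe asymptotic cones in \cite{KSTT}. The contraction argument in Lemma~\ref{fib} follows the idea of Tits' theorem on open unbounded subgroups \cite{Pra}.

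\subsection*{Organization of the paper}

\begin{itemize}
\item Section~\ref{prelim} collects the covering lemmas.
\item Section~\ref{units} studies connected neighbourhoods of the identity. Together with Lemma~\ref{cube}, it contains all that Theorem~\ref{thmV} requires.
\item Section~\ref{main} carries out the induction.
\item Section~\ref{app} derives the results stated above.
\end{itemize}

\section{Some preliminaries about coverings}\label{prelim}

Distinct points are allowed to be at distance zero. The \emph{$r$-components} of a set are its maximal subsets in which any two points are joined by an $r$-chain. We use two known facts.

\begin{itemize}
\item A connected solvable Lie group of dimension $s$ with a left-invariant Riemannian metric has Nagata dimension $s$ \cite{HP}. This applies to $\R$, to symmetric spaces of non-compact type, and to $GL_m(\R)/O_m$.
\item A space that is doubling at scales comparable to $r$ is a union of boundedly many $(r,2r)$-small sets: colour a maximal $r$-separated set greedily.
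\end{itemize}

\begin{lem}\label{cube}
A continuous map from $[0,1]^j$ to a manifold of dimension less than $j$ sends some pair of opposite faces to intersecting sets.
\end{lem}
\bpr Otherwise, pull back a fine open cover of the image of multiplicity at most $j$. No member of the resulting cover meets two opposite faces, contrary to Lebesgue's covering theorem.\epr

\begin{lem}\label{union}
Suppose that $r_i\leq r_{i+1}/5$ for $0\leq i\leq D$, and that $Z_i$ is $(r_i,r_{i+1}/5)$-small for $1\leq i\leq D$. Then $Z_1\cup\dots\cup Z_D$ is $(r_0,r_{D+1})$-small.
\end{lem}
\bpr We show by induction that $Z_1\cup\dots\cup Z_i$ is $(r_0,3r_{i+1}/5)$-small. We need only consider an $r_0$-chain that meets $Z_i$. Its successive visits to $Z_i$ are within $3r_i/5+2r_0\leq r_i$ of each other, and each of its points is within $r_i$ of a visit. So its diameter is at most $r_{i+1}/5+2r_i$.\epr

The next lemma and Section~\ref{main} take place in a countably saturated nonstandard universe, for instance an ultrapower. There, $O(\cdot)$ hides a standard constant, $\approx$ means infinitely close, and $\st$ is the standard part. Chains, paths and covers are internal, and topological notions for internal objects have their internal meaning.

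Let $\ZZ$ be a class of internal metric spaces. We write $\asdim\ZZ\leq e$ if for every standard $r$ there is a standard $\Delta$ such that each member of $\ZZ$ is a union of $e+1$ sets that are $(r,\Delta)$-small.

\begin{lem}\label{hur}
\textnormal{(a)} Let $\asdim\mathcal Y\leq e$ and let $D$ be standard. Suppose that, for every standard $R$, each member of $\ZZ$ is a union of $D$ sets whose $R$-components admit internal distance-preserving maps to members of $\mathcal Y$. Then $\asdim\ZZ\leq e$.

\textnormal{(b)} Let $\asdim\{\Sigma\}\leq s$, and let each $Z\in\ZZ$ carry an internal map $f:Z\to\Sigma$. Suppose that for every standard $r$ there is a standard $r'$ such that these maps send $r$-chains to $r'$-chains. Suppose also that, for every standard $B$, the internal subsets $Z_1$ of members of $\ZZ$ with $\Diam f(Z_1)\leq B$ form a class with $\asdim\leq e$. Then $\asdim\ZZ\leq e+s$.
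\end{lem}
\bpr (a) Given $r_0$, choose standard $r_{i+1}\geq5r_i$ such that, for $1\leq i\leq D$, every member of $\mathcal Y$ is a union of $e+1$ sets that are $(r_i,r_{i+1}/5)$-small. Take $R=r_D$. Cover each $R$-component of the $i$-th set at scale $r_i$, unite the sets bearing the same index, and apply Lemma~\ref{union}.

(b) We first recall Kolmogorov's trick. Let $A_1,\dots,A_l$ be $(3r,\Delta)$-small, with each point in at least $l-e\geq1$ of them. Let $A_j'$ be the $r$-neighbourhood of $A_j$, and let $A'_{l+1}$ consist of the points lying in exactly $l-e$ of $A'_1,\dots,A'_l$. For $x\in A'_{l+1}$ we have $\{j:x\in A_j\}=\{j\leq l:x\in A_j'\}$, so this set is constant along $r$-chains in $A'_{l+1}$. Hence the $l+1$ new sets are $(r,\Delta+2r)$-small, and each point lies in at least $l+1-e$ of them. So a bound $\asdim\leq e$ gives, for every standard $l>e$, covers by $l$ small sets in which each point is covered $l-e$ times.

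Put $l=e+s+1$ and fix $r_0=r$. Cover $\Sigma$ by $(r',B)$-small sets $A_1,\dots,A_l$, each point being covered $e+1$ times. Also write $\Sigma=\Sigma_1\cup\dots\cup\Sigma_{s+1}$, where the $\Sigma_i$ are $(B,B')$-small. Choose standard $r_{i+1}\geq 5r_i$ so that the preimage of each $B$-component of $\Sigma_i$ is covered $s+1$ times by $l$ sets that are $(r_i,r_{i+1}/5)$-small. Let $E_j$ be the union of all these sets with index $j$.

Since $(e+1)+(s+1)>l$, the sets $E_j\cap f^{-1}(A_j)$ cover $Z$. The image of an $r$-chain in one of them has diameter at most $B$, so it meets at most one $B$-component of each $\Sigma_i$. By Lemma~\ref{union} the chain has diameter at most $r_{s+2}$.\epr

\section{Connected neighbourhoods of the identity}\label{units}

Let $G$ be a simply connected Lie group of dimension $m$, with Lie algebra $\g$. A \emph{unit} is an open, connected, symmetric, relatively compact neighbourhood of $1$. Positive powers of a unit are units. We write $[x,y]=xyx^{-1}y^{-1}$.

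\subsection{A norm attached to a unit}

There are $N=N(m)$ and an identity for $m\times m$ matrices of the form
\begin{equation}\label{trace}
x_1\cdots x_N=\sum_\tau c_\tau\,\tr(w_{\tau,1})\cdots\tr(w_{\tau,l_\tau})\,w_{\tau,0}.
\end{equation}
In each term $l_\tau\geq1$, the words under the traces are non-empty, and every letter is used exactly once \cite{Pro}. Indeed, by the Nagata--Higman theorem, $x_1\cdots x_N$ is a linear combination of multilinear expressions $w\big(\sum_{\sigma\in S_m}w_{\sigma(1)}\cdots w_{\sigma(m)}\big)w'$ with non-empty $w_i$. One then applies the polarized Cayley--Hamilton theorem to the inner sums.

Put $c_0=2+m^N\sum|c_\tau|$. For a unit $U$, define
$$\lambda(U)=c_0\sup\{|\mu|^{1/j}:\ 1\leq j\leq N,\ \mu\text{ an eigenvalue of }\Ad g,\ g\in U^j\}.$$

\begin{lem}\label{norm}
Let $\lambda=\lambda(U)$, and let $A$ be the closed absolutely convex hull of $\bigcup_{0\leq j<N}\lambda^{-j}\Ad(U^j)$. Then $A$ is the unit ball of a submultiplicative norm $\|\cdot\|_U$ on the algebra spanned by $\Ad G$, and $\|\Ad u\|_U\leq\lambda$ for $u\in U$.
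\end{lem}
\bpr If $g\in U^j$ with $j\leq N$, then $|\tr\Ad g|\leq m(\lambda/c_0)^j$. So (\ref{trace}) gives $\lambda^{-N}\Ad(U^N)\subset A$. It follows that $\lambda^{-1}\Ad(U)A\subset A$, and hence that $AA\subset A$. The set $A$ is compact, and it spans the algebra because $U$ generates $G$.\epr

\subsection{A convex body containing the commutators}

\begin{lem}\label{body}
There is an integer $C=C(m)\geq 2m$ with the following property. For every unit $U$, with $\lambda=\lambda(U)$, there is a symmetric convex body $\Omega\subset\g$ such that:
\begin{itemize}
\item[(a)] $\Ad(U)\Omega\subset\lambda\Omega$ and $\|\ad Y\|_U\leq1$ on $\Omega$; moreover $(\exp\Omega)^2$ is covered by $13^m$ left translates of $\exp\Omega$;
\item[(b)] $\exp\Omega\subset U^C$;
\item[(c)] for each $u\in U$ there are $1=u_0,u_1,\dots,u_l=u$ in $U$, with $l\leq\lambda^C$, such that $[u_i^{-1}u_{i+1},u']\in\exp\Omega$ for all $i<l$ and all $u'\in U$.
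\end{itemize}
\end{lem}
\bpr Write $\|\cdot\|=\|\cdot\|_U$, and let $\delta=c\lambda^{-3N}$ with $c=c(m)>0$ small. Let $T$ be the set of endpoints of paths in $\g$ that start at $0$ and along which $\|\ad Y\|\leq\delta$ and $\exp Y\in U^6$.

As $G$ is simply connected, $\exp$ embeds the centre of $\g$ as a closed subgroup. The set $\{\|\ad Y\|\leq1\}$ is compact modulo the centre. On this set $\exp$ is therefore proper, and it is also a local diffeomorphism. So $T$ is a bounded neighbourhood of $0$. Moreover, a path in $U^6$ that starts at $1$ and satisfies $\|\Ad-1\|\leq\delta/2$ lifts through $\exp$ to a path with $\ad Y=\log\Ad$. Such a path thus ends in $\exp T$.

Let $\Omega$ be the closed convex hull of $AT$, and let $|\cdot|$ be the corresponding norm on $\g$. We have $|aY|\leq\|a\|\,|Y|$. Checking on the generators $\lambda^{-j}\Ad(g)Y$, we get $\|\ad Y\|\leq\lambda^N\delta|Y|$ for all $Y$. Thus
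\begin{equation}\label{bracket}
|[Y,Y']|\leq c\lambda^{-2N}|Y|\,|Y'|.
\end{equation}
By the Campbell--Hausdorff formula, $(\exp\Omega)^2\subset\exp(3\Omega)$. Also $\exp Y'\in\exp Y\exp\Omega$ whenever $Y,Y'\in3\Omega$ and $|Y-Y'|\leq1/2$. This proves (a).

(b) The set $T'=\Ad(U^N)T$ is path connected and contained in $\lambda^N\Omega$, and $\exp T'\subset U^{2N+6}$. Its closed absolutely convex hull contains $\Omega$. Choose a basis $Y_1,\dots,Y_m\in T'$ whose determinant is at least half the supremum in absolute value. In this basis, all points of $T'$ and of $\Omega$ have coordinates in $[-2,2]$.

Let $y_i:[0,1]\to T'$ join $0$ to $Y_i$, and put
$$\gamma_i(t)=\exp(\lfloor t\rfloor Y_i)\exp\big(y_i(t-\lfloor t\rfloor)\big),\qquad L=2m+5.$$
If $c$ is small, (\ref{bracket}) and the Campbell--Hausdorff formula give
$$\gamma_1(t_1)\cdots\gamma_m(t_m)=\exp\Psi(t)\qquad (t\in[-L,L]^m),$$
where $\Psi$ is continuous and differs from the sum of the $2m$ exponents by an element of $\Omega$. In coordinates, $\|\Psi(t)-t\|_\infty\leq2m+3$. For $z\in[-2,2]^m$, the map $t\mapsto z+t-\Psi(t)$ therefore preserves $[-L,L]^m$, and has a fixed point by Brouwer's theorem. So the image of $\Psi$ contains $\Omega$, and $\exp\Omega\subset U^{m(L+1)(2N+6)}$.

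(c) Cover $\Ad U\subset\lambda A$ by at most $\lambda^C$ open balls of diameter $\delta/(8\lambda^3)$. Since $U$ is connected, there are $1=u_0,\dots,u_l=u$ in $U$, with $l\leq\lambda^C$, such that consecutive terms have their images in a common ball. Then $w=u_i^{-1}u_{i+1}$ satisfies $\|\Ad w^{\pm1}-1\|\leq\delta/(8\lambda^2)$. If $u'_t$ joins $1$ to $u'$ in $U$, the path $[w,u'_t]$ stays in $U^6$ and satisfies $\|\Ad-1\|\leq\delta/2$. So it ends in $\exp T\subset\exp\Omega$.\epr

\subsection{Doubling}

\begin{prop}\label{doubling}
For all $m$ and $\lambda_0$ there are integers $\rho,D$ such that, for every unit $U$ with $\lambda(U)\leq\lambda_0$, the set $U^{2\rho}$ is covered by $D$ left translates of $U^\rho$.
\end{prop}
\bpr In this proof, ``bounded'' means bounded in terms of $m$ and $\lambda_0$. Take $C$ and $E=\exp\Omega$ from Lemma~\ref{body}. By (a), $uEu^{-1}\subset E^{\lceil\lambda_0\rceil}$ for $u\in U$. By (c) and the identities
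$$[ab,x]=a[b,x]a^{-1}[a,x],\qquad [a,xy]=[a,x]\,x[a,y]x^{-1},$$
the commutators of elements of a bounded power of $U$ lie in a bounded power of $E$.

Put $\rho_i=10^{m+2-i}C$. We try to choose paths $\gamma_i:[0,1]\to U^{\rho_i}$ for $i=1,\dots,m+1$. Each starts at $1$ and is a concatenation of $\rho_i$ left translates of paths in $U$. Given $\gamma_1,\dots,\gamma_{i-1}$, let $P_i$ be the product of their images, in this order, with $P_1=\{1\}$. We ask that
$$\gamma_i(1)\notin P_i^{-1}P_i\,U^{3\rho_{i+1}}.$$
If all these choices were possible, the map $t\mapsto\gamma_1(t_1)\cdots\gamma_{m+1}(t_{m+1})$ would send the faces $t_i=0$ and $t_i=1$ to disjoint sets for every $i$, since $2\sum_{j>i}\rho_j\leq3\rho_{i+1}$. This contradicts Lemma~\ref{cube}. Hence, for some $i\leq m+1$,
$$U^{\rho_i}\subset P_i^{-1}P_i\,U^{3\rho_{i+1}}.$$

The image of $\gamma_j$ lies in $\FF_jU$, where $\FF_j\subset U^{\rho_j}$ has at most $\rho_j$ elements. In an element of $P_i^{-1}P_i$, move the factors from $U$ to the right, and collect the commutators that this creates. We obtain $P_i^{-1}P_i\subset\FF E^bU^{2m}$ with $|\FF|$ and $b$ bounded. By (a) and (b), $E^b$ is covered by boundedly many left translates of $U^C$. Since $C+2m+3\rho_{i+1}\leq\rho_i/2$, we get $U^{\rho_i}\subset\FF'U^{\rho_i/2}$ with $|\FF'|$ bounded. Iterating this inclusion gives the result with $\rho=\rho_1$.\epr

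\section{Uniform control of the Nagata dimension}\label{main}

\subsection{The inductive statement}

Let $G$ be an internal simply connected Lie group of standard dimension $m$. A \emph{pair} $(U,K)$ consists of an internal unit $U$ and an internal closed subgroup $K$ normalizing $U$. We set $n=\dim G/K$ and
$$d(x,y)=\min\{j:\ x^{-1}y\in U^jK\},\qquad\Gamma_0=\bigcup_{j\in\N}U^j,\qquad\Gamma=\Gamma_0K.$$
Thus $d(x,y)$ is finite exactly when $x^{-1}y\in\Gamma$.

For a hyperreal $\lambda\geq2$, let
$$\OO=\{x:\ |x|\leq\lambda^j\text{ for some }j\in\N\},\qquad \mm=\{x:\ |x|\leq\lambda^{-j}\text{ for all }j\in\N\}.$$
We write $\equiv$ for congruence modulo $\mm$. Every internal subset of $\mm$ is bounded by an element of $\mm$. By saturation, so is every countable union of such subsets. The ring $\OO$ is convex in a real closed field. So a maximal subfield $k\subset\OO$ containing $\R$ is real closed and maps isomorphically onto $\OO/\mm$. For $x\in\OO$, let $\bar x\in k$ be congruent to $x$.

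\begin{defn}
A \emph{frame} for $(U,K)$ is a number $\lambda\geq 2$ together with a basis of $\g$ in which $\Ad K$ is orthogonal and $\Ad U$ has entries in $\OO$. If $\Ad g\in GL_m(\OO)$, we write $\bar g\in GL_m(k)$ for its reduction, and we call $g$ \emph{negligible} if $\bar g=1$. The \emph{complexity} of the frame is the dimension of the Zariski closure $M$ of the reduction of $\Gamma$.
\end{defn}

The induction is on the complexity. At each step we replace a fibre by a thin open neighbourhood of it, which creates extra directions. The next notion records them, so that they are not counted twice.

\begin{defn}
A \emph{gauge of rank $q\in\N$} is an internal map $F:G\to{}^*\R^q$, finite on $\Gamma$ and with $F(1)=0$, such that:
\begin{itemize}
\item[(G1)] $|F(x)-F(y)|\approx|F(x^{-1}y)|$ for all $x,y\in\Gamma$;
\item[(G2)] the image under $\st F$ of the negligible elements of $\Gamma_0$ is coarsely dense in $\R^q$.
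\end{itemize}
For standard $B$, let $\ZZ_B$ be the class of internal sets $Z\subset G$, with the metric $d$, such that $|F(x^{-1}y)|\leq B$ whenever $x,y\in Z$ are at finite distance.
\end{defn}

The class $\ZZ_B$ is invariant under left translations. By (G1), moving the points of its members by a bounded distance changes $B$ by a bounded amount.

\begin{rem}\label{milnor}
By (G1), each element of $\Gamma$ induces an isometry of $\st F(\Gamma)$, which extends to $\R^q$. Suppose that $\TT\subset\Gamma_0$ is finite, and that $\st F(\TT)$ comes within $b>0$ of every point of the sphere of radius $2b$. Then any vector of norm at least $2b$ is shortened by at least $b$ by some $\tau^{-1}$, $\tau\in\TT$. So every $y\in\R^q$ is within $2b$ of $\st F(\TT^j)$ for some $j\leq|y|/b$. Condition (G2) provides such a set $\TT$ consisting of negligible elements.
\end{rem}

\begin{prop}\label{induction}
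For every pair with a frame and a gauge of rank $q$, we have $q\leq n$, and $\asdim\ZZ_B\leq n-q$ for every standard $B$.
\end{prop}

The proof occupies the rest of this section. We begin by normalizing the frame. Let $\mathbf B$ be its Euclidean unit ball, and let $A$ be as in Lemma~\ref{norm}. The convex hull of $A\mathbf B$ is invariant under $\Ad K$ and lies between $\mathbf B$ and $\lambda^{O(1)}\mathbf B$. Take an orthonormal basis for its John ellipsoid. The change of basis lies in $GL_m(\OO)$, so it preserves complexity and negligibility.

Next replace $\lambda$ by $\lambda(U)\in\OO$. This can only shrink $\OO$ and enlarge $\mm$, so negligible elements remain negligible. The complexity does not increase either. Indeed, evaluate the monomials of degree at most $j$ on $\Ad\Gamma$. The Hilbert function of $M$ at $j$ is the largest size of a minor of the resulting matrix that is invertible in $\OO$, and this can only drop when $\OO$ shrinks.

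So we may assume that \emph{$\lambda=\lambda(U)$ and that the operator norm is at most $\sqrt m\,\|\cdot\|_U$}. For an invertible element $\mu$ of $\OO[i]$, put $v(\mu)=\st(\log|\mu|/\log\lambda)$. Call $g\in\Gamma_0$ \emph{hyperbolic} if $\Ad g$ has an eigenvalue $\mu$ with $v(\mu)\neq0$.

\subsection{The case without hyperbolic elements}

In this case no induction is needed. By the definition of $\lambda(U)$, the number $\lambda$ is finite, and all eigenvalues on $\Gamma_0$ have modulus $\approx1$. By overspill and Remark~\ref{milnor}, the following hold for some standard $C$ and every sufficiently small infinite integer $\omega$:
\begin{itemize}
\item $\lambda(U^j)\leq2c_0$ for $1\leq j\leq\omega$;
\item (G1) holds on $U^\omega K$ with error at most $1$;
\item every $y$ with $|y|\leq\omega$ is within $C$ of some $F(g)$ with $d(1,g)\leq C|y|+C$.
\end{itemize}

Let $\nu=\lfloor\sqrt\omega\rfloor$. Let $\bar X$ be the metric space obtained from the points at distance $O(\nu)$ from $1$, with distance $\st(d/\nu)$, by identifying points at distance zero. Let $o$ be the class of $1$. This space is complete and geodesic. It is doubling by Proposition~\ref{doubling} applied to the $U^j$, hence proper and finite dimensional.

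The group $G_\nu=\bigcup_{j\in\N}U^{j\nu}$ acts transitively on $\bar X$, through a homomorphism $\theta$. By the Montgomery--Zippin theorem, the isometry group of a homogeneous, finite dimensional, locally compact, connected and locally connected metric space is a Lie group (see \cite{MZ,Gr}). So the closure $H$ of $\theta(G_\nu)$ is a Lie group, and $\bar X=H/H_o$ is a manifold.

\begin{lem}\label{dimlimit}
We have $\dim\bar X\leq n$.
\end{lem}
\bpr Let $\h_1\subset\h=\Lie H$ be the span of the vectors $Y'=\Ad(\theta(g))Y-Y$, where $g\in G_\nu$ and $Y\in\h$. For such a vector, the path $\exp(tY')$, $0\leq t\leq1$, is uniformly approximated in $H$ by images of internal paths in $G_\nu$. To see this, let $g_t$ join $1$ to $g$ in $G_\nu$. For a large standard $l$, choose $w\in G_\nu$ with $\theta(w)=\exp(Y/l+O(l^{-2}))$. As $\theta(g_t)$ stays in a compact set, the image of the path $[g_t,w]$ stays within $O(1/l)$ of $1$. It ends at $\exp(Y'/l+O(l^{-2}))$. Now concatenate $l$ translates of this path.

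Let $a$ be the codimension of $\h_1+\h_o$ in $\h$, and let $b=\dim\bar X-a$. Linear forms vanishing on $\h_1+\h_o$ are invariant under $\Ad H$, so they define closed invariant $1$-forms on $\bar X$. Their local primitives give a submersion $p$ from a neighbourhood of $o$ to $\R^a$, with $p(o)=0$ and
$$p(hx)=p(ho)+p(x)\qquad\text{whenever $ho$ and $x$ are close to $o$.}$$
All choices below are small enough for this formula to apply.

Choose short vectors $Y'_1,\dots,Y'_b$ of the above form that give a basis of $(\h_1+\h_o)/\h_o$. Put $\sigma(x)=\exp(x_1Y'_1)\cdots\exp(x_bY'_b)$ for $x\in[0,1]^b$. Then $p(\sigma(x)o)=0$. The map $x\mapsto\sigma(x)o$ is injective, so it sends opposite faces to sets at distance more than $4\eta$, for some standard $\eta>0$.

Let $l=2a+5$, and choose a standard $\delta>0$ with $al\delta<\eta$. Choose a basis $e_1,\dots,e_a$ of maximal absolute determinant in $p(B(o,\delta))$, the ball being closed. In this basis $p(B(o,\delta))\subset[-1,1]^a$. Since the powers of $U$ are path connected, there is a path in $G_\nu$ from $1$ whose image in $\bar X$ stays in $B(o,\delta)$ and ends in $p^{-1}(e_i)$. Let $\gamma_i:[0,l]\to G_\nu$ be the concatenation of $l$ translates of it, and put $\phi(t)=\gamma_1(t_1)\cdots\gamma_a(t_a)$. Then $\phi(t)o$ is within $\eta$ of $o$, and $\|p(\phi(t)o)-t\|_\infty\leq a+1$.

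By the first paragraph, $\sigma$ has an internal continuous approximation $\tilde\sigma$ with values in $G_\nu$. We take it so close that $\tilde\sigma(x)o$ is within $\eta$ of $\sigma(\st x)o$ and $\|p(\tilde\sigma(x)o)\|_\infty\leq1$. Consider the map $(x,t)\mapsto\tilde\sigma(x)\phi(t)$. Opposite $x$-faces have disjoint images in $\bar X$, by the choice of $\eta$. Opposite $t$-faces are separated by $p$, since $l>2(a+2)$. So opposite faces have disjoint images in $G/K$, and Lemma~\ref{cube} gives $a+b\leq n$.\epr

The map $\bar F=\st(F/\nu):\bar X\to\R^q$ is well defined, Lipschitz and onto. It satisfies $|\bar F(hx)-\bar F(hy)|=|\bar F(x)-\bar F(y)|$ for $h\in H$. So it is equivariant for a continuous transitive action of $H$ on $\R^q$, and hence it is a submersion. Thus $q\leq n$, and $\bar F^{-1}(0)$ is a submanifold of dimension at most $n-q$.

Suppose that $\asdim\ZZ_B\leq n-q$ fails at the standard scale $r$. By saturation, there are $Z\in\ZZ_B$ and an infinite $\omega$ such that $Z$ is not a union of $n-q+1$ sets that are $(r,\omega)$-small. After decreasing $\omega$, the construction above applies, and $|F(x^{-1}y)|\leq B$ for all $x,y\in Z$ with $d(x,y)\leq\omega$.

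By doubling, $Z$ is a union of $(\nu,2\nu)$-small sets $Z_1,\dots,Z_D$, with $D$ standard. Translate a $\nu$-component of some $Z_i$ so that it contains $1$. Its image in $\bar X$ then lies in the compact set $W=B(o,2)\cap\bar F^{-1}(0)$, of dimension at most $n-q$. For each standard $\delta>0$ there is a standard $\delta'\in(0,\delta)$ such that $W$ is a union of $n-q+1$ sets that are $(\delta',\delta)$-small. Represent a fine finite net of $W$ by points of $G$, and colour each point of the component like a nearest representative. This covers the component by $n-q+1$ internal $(\delta'\nu/2,2\delta\nu)$-small sets.

Put $r_{D+1}=\nu$. Choose $r_D,\dots,r_1$ in this order, each a positive standard multiple of $\nu$ with $r_i\leq r_{i+1}/5$, so that every component is a union of $n-q+1$ sets that are $(r_i,r_{i+1}/5)$-small. Cover the components of $Z_i$ at scale $r_i$. By Lemma~\ref{union} with $r_0=r$, the set $Z$ is a union of $n-q+1$ sets that are $(r,\nu)$-small. This contradiction settles the present case.

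\subsection{Fibering over a symmetric space}

From now on, $\Gamma_0$ contains a hyperbolic element $g_0$. Let $M^0$ be the identity component of $M$, and let
$$\widehat G=\{g\in G:\ \Ad g\in GL_m(\OO),\ \bar g\in M^0(k)\},\qquad K_1=K\cap\widehat G.$$
Take a regular function on $GL_m$, defined over $k$, that equals $1$ on $M^0$ and $0$ on the rest of $M$. On elements reducing into $M$ its values are $\equiv0$ or $\equiv1$. Among these elements, $\widehat G$ is thus defined by the internal open condition that the value exceeds $1/2$. It follows that $\Gamma_0\subset\widehat G$, because $U$ is connected, and that $K_1$ is an internal open subgroup of $K$. Every component of $M$ meets the reduction of $\Gamma$, hence that of $K$. So the elements reducing into $M$ form the set $\widehat GK$.

\begin{lem}\label{fib}
There are a standard space $\Sigma$, which is $\R$ or a symmetric space of non-compact type, and an internal map $f:G\to{}^*\Sigma$, continuous on $\Gamma_0$, with the following properties. We write $o=f(1)$ and $\ell(g)=d_\Sigma(o,f(g))$.
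\begin{itemize}
\item[(i)] For $x,y\in\widehat G$ we have $\ell(x)=O(\log\lambda)$ and $d_\Sigma(f(x),f(y))\equiv\ell(x^{-1}y)$. On $K_1$ and on negligible elements, $\ell\equiv0$. The elements of $\widehat G$ with $\ell\equiv0$ reduce into a proper algebraic subgroup of $M^0$.
\item[(ii)] For every standard $B$ there are a standard $C$ and an internal continuous map $\sigma:B_\Sigma(o,B\log\lambda)\to U^C$ with $\sigma(o)=1$ and $d_\Sigma(f(\sigma(x)),x)\equiv0$.
\item[(iii)] For every $\eps_0\in\mm$ there is a positive $\eps\in\mm$ with $\eps_0/\eps\approx0$, and a finite set $\TT'\subset\Gamma_0$ of negligible elements, such that $\eps^{-1}\exp_o^{-1}f(\TT')$ is infinitely close to a $\frac12$-net of the unit sphere.
\end{itemize}
\end{lem}

\bpr The semisimple part of $\bar g_0$ lies in a maximal torus of $M^0$. Every character of this torus is a rational combination of characters of $M^0$ and roots of its reductive quotient. Since $g_0$ is hyperbolic, one of the following occurs.
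\begin{itemize}
\item[(A)] Some character $\chi$ of $M^0$ has $v(\chi(\bar g_0))\neq0$. Let $\pi$ be the product of $\chi$ with its conjugate over $k$. It is defined over $k$.
\item[(B)] The element $\bar g_0$ has an eigenvalue with $v\neq0$ on a simple ideal $\q$ of the semisimple quotient of $\Lie M$ over $k$. Let $\pi$ be the action on $\q$. It maps $M^0$ onto the adjoint group $Q$ of $\q$.
\end{itemize}
We write $\pi(g)$ for $\pi(\bar g)$. Extend the entries of $\pi$ to regular functions on $GL_m$ over $k$, and compose with $\Ad$. This gives an internal continuous map $\tilde\pi$ on $G$, with $\tilde\pi(1)=1$ and $\tilde\pi\equiv\pi$ on $\widehat G$.

\step{Case (A).} Take $\Sigma=\R$ and $f=\log|\tilde\pi|$, with $f=0$ where $\tilde\pi=0$. Characters of compact groups have modulus $1$. By Tarski's transfer principle, $|\pi|=1$ on $M^0(k)\cap O_m(k)$. This gives (i).

For any standard $B$, powers of $g_0^{\pm1}$ provide a path $\gamma$ in $\Gamma_0$ along which $f$ goes from $0$ to more than $B\log\lambda$. After discarding an initial segment, $h=f\circ\gamma$ vanishes at $0$ and is positive on $(0,1]$. Put
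$$\beta(u)=\gamma(0)^{-1}\gamma(u),\qquad\beta(-u)=\beta(u)^{-1},\qquad h(-u)=-h(u).$$
Then $f\circ\beta\equiv h$ on $[-1,1]$, and $h$ vanishes only at $0$.

We claim that for each standard $j$ there are a standard $C$ and $\eta\in\mm$ such that every $g\in U^j$ is joined to $1$ by a path in the open set
$$\{x\in U^C:\ |f(x)|<|f(g)|+\eta\}.$$
Take $B$ with $2|f|<B\log\lambda$ on $U^j$, and let $g_t$ join $1$ to $g$ in $U^j$. On $[0,1]\times[-1,1]$, the function $h(u)-f(g_t)+tf(g)$ is positive for $u=1$ and negative for $u=-1$. So its zero set contains a continuum joining the sides $t=0$ and $t=1$. This continuum can meet these sides only at $u=0$. Its image under $(t,u)\mapsto g_t\beta(u)^{-1}$ is thus a connected set containing $1$ and $g$, and $f\equiv tf(g)$ on it. The claim follows.

To get (ii), take a positive $\eta'\in\mm$ and points $b_i=\beta(u_i)$ with $h(u_i)=i\eta'$. Here $i$ runs over enough positive and negative integers to cover the required interval, and $b_0=1$. Define $\sigma$ on $[i\eta',(i+1)\eta']$ as $b_i$ times the path that the claim provides for $b_i^{-1}b_{i+1}$.

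For (iii), fix a path in $\Gamma_0$ on which $f$ takes all values in $[0,1]$. We may assume that $\eps_0$ is positive and bounds the error in (i) on this path. Put $\eta=\sqrt{\eps_0}$, and take points $x_i$ of the path with $f(x_i)=i\eta$, for $0\leq i\leq\eta^{-1/2}$. Their number exceeds every standard power of $\lambda$. By the pigeonhole principle, $\Ad x_i\equiv\Ad x_j$ for some $i<j$. Take $\tau=x_i^{-1}x_j$, $\eps=f(\tau)$ and $\TT'=\{\tau,\tau^{-1}\}$.

\step{Case (B): the map $f$.} Group the generalized eigenspaces of $\pi(g_0)$ according to the value of $v$. This gives a non-trivial grading $\q=\bigoplus_{a\in\R}\q_a$ over $k$. The derivation acting by $a$ on $\q_a$ is $\ad\zeta$ for some $\zeta\in\q$.

There are finitely many real simple Lie algebras of each dimension. By Tarski's principle we may therefore identify $\q$ with $\q_\R\otimes k$, where $\q_\R=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$ is an Iwasawa decomposition of a standard simple Lie algebra and $\zeta\in\mathfrak a\otimes k$. The eigenvalues of $\ad\zeta$ are standard, so $\zeta\in\mathfrak a$. Let $\mathfrak u^\pm\subset\q_\R$ be the sums of its positive and of its negative eigenspaces.

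Let $\Sigma$ be the symmetric space of $Q(\R)$. We realize it as a totally geodesic set of positive definite matrices, with the action $b\cdot x=bxb^T$. By Cartan's fixed point theorem and Tarski's principle, $\pi(M^0(k)\cap O_m(k))$ fixes a point $o\in\Sigma(k)$. Let $f(g)$ be the point of ${}^*\Sigma$ nearest to $\tilde\pi(g)\cdot o$, or $o$ if $\tilde\pi(g)$ is singular. Then $f(g)\equiv\pi(g)\cdot o$ on $\widehat G$. Since $\pi(g_0)$ does not fix $o$, this gives (i).

\step{Case (B): a local section.} The Zariski closure of $\pi(\Gamma_0)$ is non-trivial, and it is normalized by the dense subgroup $\pi(\Gamma_0K_1)$ of $Q$. So it equals $Q$.

Let $\Omega$ be given by Lemma~\ref{body}, and let $Y\in\Omega$. A regular function over $k$ that vanishes on $M$ is $\equiv0$ at $e^{t\ad Y}$ for $|t|\leq1$. Taylor's formula at $t=\lambda^{-j}$, for all standard $j$, shows that $\overline{\ad Y}\in\Lie M$. So $\partial Y=d\pi(\overline{\ad Y})$ defines an $\OO$-linear map $\partial:\OO\Omega\to\q$, and
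$$\tilde\pi(\exp Y)\equiv\exp(\partial Y)\qquad(Y\in\Omega).$$
By Lemma~\ref{body}(a), the image of $\partial$ is invariant under $\pi(\Gamma_0)$. It is therefore $0$ or $\q$.

Suppose it is $0$. Take $u\in U$ and the sequence $(u_i)$ of Lemma~\ref{body}(c). Each $\pi(u_i^{-1}u_{i+1})$ commutes with $\pi(U)$, so it is central in $Q$, and hence trivial. Thus $\tilde\pi(u_i)\equiv\tilde\pi(u_{i+1})$ for all $i$. The largest of these differences lies in $\mm$ and there are at most $\lambda^C$ of them, so $\pi(u)=1$. This contradicts the density of $\pi(\Gamma_0)$.

We can thus choose $Y_1,\dots,Y_e\in\Omega$ such that the $\partial Y_i$ form a basis of $\q$ and have norm at most $1$. The map
$$t\mapsto\exp(t_1\partial Y_1)\cdots\exp(t_e\partial Y_e),\qquad t\in{}^*[-1,1]^e,$$
has finite second derivatives, and its differential at $0$ has an inverse with entries in $\OO$. So it has a $\lambda^{O(1)}$-Lipschitz right inverse $b\mapsto t(b)$, with $t(1)=0$, on
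$$\mathcal N=\{b\in Q({}^*\R):\ \|b-1\|\leq\lambda^{-j}\},$$
for some standard $j$. The map $\varsigma(b)=\prod_i\exp(t_i(b)Y_i)$ takes values in a standard power of $U$, and $\tilde\pi(\varsigma(b))\equiv b$. If $b\equiv1$, then $\varsigma(b)$ is negligible.

This proves (iii). Take $\eps\in\mm$ infinitely larger than both $|\eps_0|$ and the supremum of $d_\Sigma(f(\varsigma(b)),b\cdot o)$ over $\mathcal N$. Then apply $\varsigma$ to the transvections of length $\eps$ at $o$ in the directions of a $\frac12$-net.

\step{Case (B): a section over large balls.} Call an internal continuous map $b$ with values in $Q({}^*\R)$ \emph{liftable} if $b\equiv\tilde\pi\circ\sigma$ for an internal continuous map $\sigma$ into a standard power of $U$. Products and inverses of liftable maps are liftable. So are the constant $\pi(g_0)$ and all maps into $\mathcal N$.

Let $E\in\mathfrak u^\pm$. There is a standard $c>0$ such that $\pi(g_0)^{\mp j}E$ has norm at most $\lambda^{O(1)-cj}$, uniformly in $j\in\N$. Given a standard $C$, the map
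\begin{equation}\label{unip}
t\mapsto\exp(tE),\qquad|t|\leq\lambda^C,
\end{equation}
is therefore conjugated into $\mathcal N$ by a standard power of $\pi(g_0)$. Hence it is liftable.

The subalgebra generated by $\mathfrak u^+$ and $\mathfrak u^-$ is a non-zero ideal of $\q_\R$. So the groups $\exp\mathfrak u^\pm$ generate $Q(\R)^0$, and all constants in $Q(\R)^0$ are liftable. The restricted root system is irreducible, so every root has a Weyl conjugate that does not vanish on $\zeta$. It follows that (\ref{unip}) is liftable for every standard root vector $E$.

In $SL_2$, let $u^\pm(t)$ be the elementary matrices and $w(t)=u^+(t)u^-(-1/t)u^+(t)$. Then $\mathrm{diag}(t,1/t)=w(t)w(1)^{-1}$. So the one-parameter subgroup of each coroot is liftable on parameter intervals $|t|\leq C\log\lambda$.

For $x\in B_\Sigma(o,B\log\lambda)$, let $b(x)$ be the unique element of ${}^*(\exp\mathfrak a\exp\mathfrak n)$ with $b(x)\cdot o=x$. It depends continuously on $x$, and $b(x)^{\pm1}$ has entries in $\OO$. The coroots span $\mathfrak a$, and $\exp\mathfrak n$ has polynomial coordinates of the second kind along root vectors. Hence $b$ is a finite product of liftable maps. If $\sigma$ is a lift, then $\sigma(x)\sigma(o)^{-1}$ satisfies (ii).\epr

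\subsection{The induction step}

We keep the notation of Lemma~\ref{fib}, and put $s=\dim\Sigma$. We assume Proposition~\ref{induction} for frames of smaller complexity.

\step{Step 1: reduction to subsets of $\widehat G$.} Fix a standard $R$. The map $g\mapsto\Ad(g)O_m$ sends $R$-chains to $O(\log\lambda)$-chains in $GL_m/O_m$, which has finite Nagata dimension. So $G$ is covered by a standard number of sets, independent of $R$, whose $R$-components lie in left translates of
$$W=\{g:\ \|\Ad g^{\pm1}\|\leq\lambda^C\},\qquad C=C(R)\text{ standard}.$$

By Chevalley's theorem, $M$ is the stabilizer of a line $L$ in a representation of $GL_m$ over $k$. For $x,y\in W$, the distance between $\Ad(x)L$ and $\Ad(y)L$ in projective space lies in $\mm$ if and only if $x^{-1}y\in\widehat GK$. In particular it is at most some positive $\eta\in\mm$ whenever $d(x,y)\leq R$. Pull back a cover of projective space by $(\eta,2\eta)$-small sets, whose number depends only on the dimension of that space.

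Combining the two covers, we cover $G$ by $D$ sets, with $D$ standard and independent of $R$, whose $R$-components $P$ satisfy $P^{-1}P\subset\widehat GK$. Translate each component so that it contains $1$, and move its points into $\widehat G$ within their $K$-cosets. This preserves distances. The union of the resulting sets is an internal set $W_R\subset\widehat G$.

Let $\widehat\Gamma\subset\widehat G$ be the group generated by $U$, $K_1$ and all the $W_R$, $R\in\N$. It is a countable union of internal sets. By Lemma~\ref{hur}(a), it suffices to bound the dimension of the class of members of $\ZZ_B$ contained in $\widehat\Gamma$, for every standard $B$.

On this class, $f$ sends $r$-chains to $O(\log\lambda)$-chains, uniformly for each standard $r$. Also $\asdim\leq s$ for ${}^*\Sigma$ with the metric $d_\Sigma/\log\lambda$. By Lemma~\ref{hur}(b) and a left translation, it remains to prove that $q+s\leq n$ and that
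\begin{equation}\label{goal}
\asdim\{Z\in\ZZ_B:\ Z\subset\widehat\Gamma,\ \ \ell(x^{-1})\leq B'\log\lambda\ \ \forall x\in Z\}\leq n-q-s
\end{equation}
for all standard $B$ and $B'$.

\step{Step 2: a pair of smaller complexity.} Let $\TT$ be a finite set of negligible elements as in Remark~\ref{milnor}. Fix a section as in Lemma~\ref{fib}(ii) for each standard integer $B$. Choose a positive $\eps_0\in\mm$ that bounds the errors of all these sections, the error in (i) on $\widehat\Gamma$, and the values of $\ell$ on $K_1\cup\TT$. Then $\ell$ is symmetric and subadditive on $\widehat\Gamma$, up to $O(\eps_0)$. Take $\eps$ and $\TT'$ from (iii).

Let $j$ be standard, with $\TT\cup\TT'\subset U^j$. Let $\sigma$ be one of our sections, defined on a ball containing $f(U^j)$ and with values in $U^C$. Let $U_1$ be the component of $1$ in the open set $\{g\in U^{2C+j}:\ell(g)<3\eps\}$, and put
$$U'=\bigcup_{\kappa\in K_1}\kappa(U_1\cup U_1^{-1})\kappa^{-1}.$$
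Then $(U',K_1)$ is a pair, and $\dim G/K_1=n$. Moreover $U'\subset U^{2C+j}$, and $\ell\leq4\eps$ on $U'$. We claim that
\begin{equation}\label{connected}
\{g\in U^j:\ \ell(g)\leq2\eps\}\subset U'.
\end{equation}
Indeed, let $g_t$ join $1$ to $g$ in $U^j$. The path $\sigma(f(g_t))^{-1}g_t$ joins $1$ to $g'=\sigma(f(g))^{-1}g$, and $\ell\leq2\eps_0$ along it. If $x_t$ is the geodesic from $o$ to $f(g)$, the path $\sigma(x_t)g'$ joins $g'$ to $g$, and $\ell\leq2\eps+4\eps_0$ along it.

Let $\Gamma'$ and $d'$ be the group and the metric of the new pair, and keep the same frame. On $\Gamma'$ we have $\ell=O(\eps)\equiv0$. So by (i) the complexity has dropped.

Put $F_1=\eps^{-1}\exp_o^{-1}\circ f$ and $F'=(F,F_1)$. We check that $F'$ is a gauge of rank $q+s$ for $(U',K_1)$. The map $F_1$ is finite on $\Gamma'$. It satisfies (G1) there, because $\eps_0/\eps\approx0$ and $\exp_o$ has distortion $\approx1$ on infinitesimal balls. Since $\Gamma'\subset\Gamma$, (G1) holds for $F'$.

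For (G2), note that $\TT\cup\TT'\subset U'$ by (\ref{connected}). By Remark~\ref{milnor}, the points $\st F_1(\tau')$, with $\tau'$ in the group generated by $\TT'$, are coarsely dense in $\R^s$. Fix $\tau'$, and let $\tau$ range over the group generated by $\TT$. Then $F_1(\tau'\tau)\approx F_1(\tau')$, while the points $\st F(\tau'\tau)$ are coarsely dense in $\R^q$, with a constant independent of $\tau'$. This proves (G2).

By induction, $q+s\leq n$, and the classes $\ZZ'_{B''}$ of the new gauge have $\asdim\leq n-q-s$ for the metric $d'$.

\step{Step 3: the fibres.} Let $Z$ belong to the class in (\ref{goal}). Using one of our sections $\sigma'$ defined on $B_\Sigma(o,B'\log\lambda)$, replace each $x\in Z$ by
$$x'=x\,\sigma'(f(x^{-1})).$$
This moves points by a distance bounded in terms of $B'$. So it suffices to cover the resulting sets $Z'$.

By (i) and (ii), $\ell\leq2\eps_0$ on $Z'$. Hence $\ell(x^{-1}y)=O(\eps_0)$ and $F_1(x^{-1}y)\approx0$ for all $x,y\in Z'$. Given a standard integer $r$, carry out Step~2 with $j\geq r$. Then $Z'\in\ZZ'_{B''}$, where $B''$ does not depend on $Z$. So $Z'$ is a union of $n-q-s+1$ sets that are $(1,\Delta)$-small for $d'$, with $\Delta$ standard and independent of $Z$.

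If $x,y\in Z'$ and $d(x,y)\leq r$, then $x^{-1}y=g\kappa$ with $g\in U^r$ and $\kappa\in K\cap\widehat G=K_1$. Here $\ell(g)=O(\eps_0)$, so $d'(x,y)\leq1$ by (\ref{connected}). On the other hand, $d\leq(2C+j)d'$. Our sets are therefore $(r,(2C+j)\Delta)$-small for $d$. This proves (\ref{goal}), and with it Proposition~\ref{induction}.\epr

\section{Application to homogeneous Riemannian manifolds}\label{app}

\subsection{Nagata dimension and doubling}\label{appN}

Let $X$ be homogeneous of dimension $n$, with base point $x_0$. Write $X=G/K$, where $G$ is the universal cover of the identity component of $\Isom(X)$. Then $\dim G\leq n(n+1)/2$ and $\Ad K$ is compact. Give $G$ a Riemannian metric, invariant on the left under $G$ and on the right under $K$, for which $G\to X$ is a Riemannian submersion. The open ball $U$ of radius $r$ about $1$ is a unit normalized by $K$, and
\begin{equation}\label{balls}
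U^jK=\{g:\ d_X(x_0,gx_0)<jr\}\qquad\forall j\geq1.
\end{equation}

\step{Proof of Theorem~\ref{thmN}.} Suppose that it fails in dimension $n$. Then there are an internal $X$, a scale $r$ and an infinite $\omega$ such that $X$ is not a union of $n+1$ sets that are $(r,\omega r)$-small. The pair $(U,K)$ above has a frame, since $\Ad K$ is compact. Apply Proposition~\ref{induction} with the gauge of rank $0$ and $Z=G$. We cover $G$ by $n+1$ sets that are $(2,\Delta)$-small for $d$, with $\Delta$ a standard integer. By (\ref{balls}), their images in $X$ are $(r,\Delta r)$-small, a contradiction.\epr

\step{Proof of Theorem~\ref{thmV}.} If $X$ has polynomial growth, so does the identity component of $\Isom(X)$. By the theorem of Guivarc'h and Jenkins \cite{Gu,J}, all its adjoint eigenvalues then have modulus $1$. (For compact $X$ this is clear.) So $\lambda(U)=c_0$ for every $r$. By Proposition~\ref{doubling} and (\ref{balls}), an open ball of radius $2\rho r$ in $X$ is covered by $D$ balls of radius $\rho r$. As $r$ is arbitrary, $V$ is doubling with constant $D$.

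If $X$ is compact, take $x,y$ at distance $\delta=\Diam X$. The function
$$(\delta/2-d_X(x,\cdot))_+-(\delta/2-d_X(y,\cdot))_+$$
has mean zero by homogeneity. Its Rayleigh quotient is at most $16\delta^{-2}V(\delta/2)/V(\delta/4)$.\epr

\subsection{The A-profile and distortion}\label{appA}

\noindent\textbf{Proof of Theorem~\ref{thmA}.} Given $t$, put $r=t/(C_n+1)$, and cover $X$ by $n+1$ sets that are $(r,C_nr)$-small. For each $r$-component $P$ of one of these sets, let $e_P$ be the $L^p$-normalized indicator function of a ball of radius $r/2$ centred in $P$. Define
$$\psi_{t,x}=\frac1{2n+2}\sum_P\big(r/2-d_X(x,P)\big)_+\,e_P.$$
At each $x$ at most $n+1$ terms are non-zero, so $x\mapsto\psi_{t,x}$ is $1$-Lipschitz. The function $\psi_{t,x}$ vanishes outside $B(x,t)$, and its norm is at least $r/(4n+4)$. So we can take $a_n=1/(4(n+1)(C_n+1))$.

Now suppose that $\Isom(X)$ is amenable. Consider the non-negative families that have these three properties and obey the same uniform bound as $\psi_t$. Their kernels $\psi_x(y)^p$ form a non-empty invariant subset of $L^\infty(X\times X)$. This set is convex, because $(a,b)\mapsto|a^{1/p}-b^{1/p}|^p$ is convex. It is also bounded and closed under almost everywhere convergence, hence weak-$*$ compact. A fixed point of $\Isom(X)$ in it gives an equivariant family.\epr

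\step{Proof of Corollary~\ref{corD}.} As $L^2$ embeds isometrically into $L^p$, we may assume $p\geq2$. Rescale $X$ so that the least positive distance in $Y$ is $1$. As in \cite{T}, take the $\ell^p$-sum of the maps $\psi_t$ over dyadic $t\in[1/8,\Diam Y]$. Its Lipschitz constant is at most $(4+\log_2\Phi(Y))^{1/p}$. For distinct $x,y\in Y$, some such $t$ lies between $d_X(x,y)/8$ and $d_X(x,y)/4$. The supports of $\psi_{t,x}$ and $\psi_{t,y}$ are then disjoint, so the images of $x$ and $y$ are at distance at least $a_nd_X(x,y)/8$. This gives the bound in terms of $\Phi(Y)$.

For the bound in terms of $|Y|$ we combine Theorem~\ref{thmN} with two known results. The modulus of padded decomposability $\alpha_Y$ of a finite metric space is bounded in terms of its Nagata dimension and constant \cite{NS}, and $c_p(Y)=O\big(\alpha_Y^{1-1/p}(\log|Y|)^{1/p}\big)$ \cite{KLMN}.\epr

\end{document}
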